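\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\phi}{\varphi}

\newcounter{pph}[section]
\renewcommand{\thepph}{\thesection.\arabic{pph}}
\newcommand{\pph}{\par\bigskip\refstepcounter{pph}{\bf\thepph.}\ }
\newcommand{\pf}{\par\medskip{\bf Proof.}\ }

\title{THE MULTIPLICATIVE RANK OF A RATIONAL FUNCTION ON A GRID}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{center}
\parbox{340pt}{\small {\bf Abstract.}
We show that the values of a rational function $F(x,y)$ on a product of two
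sets of $m$ complex numbers generate a multiplicative group of rank at least
$c\,(m/\log m)^{1/2}$, unless $F=g(x)h(y)$. The constant depends only on the
degree of $F$. As an application, we obtain an Erd\H{o}s--Tur\'an theorem on
prime factors, with a power in place of the logarithm, for every polynomial
that is not such a product.}
\end{center}

\bigskip

\section{Erd\H{o}s--Tur\'an problems and Cauchy determinants}

How few primes can divide the values of a polynomial on a Cartesian product?
Erd\H{o}s and Tur\'an \cite{ET34} proved that the pairwise sums of $m$ positive
integers involve at least $c\log m$ primes. Logarithmic bounds were then found
for $a+b$ with $a,b$ taken from two different sets \cite{GST86}, and for $ab+1$
\cite{GSS96}. F\"uredi and Gyarmati \cite[Conjecture 1]{FG26} have recently
conjectured that a theorem of this type holds for every integer polynomial that
is not of the form $g(x)h(y)$. We treat the problem for two large sets. We allow
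arbitrary rational functions and arbitrary complex arguments, and the bound we
obtain is a power whose exponent does not depend on the function.

\pph {\bf Multiplicative rank.}
Let $F=P/Q$, where $P,Q\in\C[x,y]$ are nonzero and coprime. We say that $F$ has
\emph{degree at most $d$} if $P$ and $Q$ have degree at most $d$ in each
variable. We call $F$ \emph{split} if $F=g(x)h(y)$ for some rational functions
$g,h$. For finite sets $A,B\subset\C$ put
$$F(A,B)=\{F(a,b):\ a\in A,\ b\in B,\ P(a,b)Q(a,b)\ne0\},$$
and let $\rk F(A,B)$ be the rank of the subgroup of $\C^*$ generated by this
set. For a set of integers, the rank is at most the number of primes that
divide its elements.

Our result, Theorem \ref{main}, is that for non-split $F$ and large
$m=\min(|A|,|B|)$,
$$\rk F(A,B)\ \ge\ c_d\,(m/\log m)^{1/2}.$$
Split functions have to be excluded. If $g$ and $h$ are nonconstant, one can
choose arbitrarily large $A$ and $B$ for which $g(A)$ and $h(B)$ consist of
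powers of $2$. Some condition on the smaller set is needed too, even over $\Z$:
take $F=x+(y-1)(y-2)$, $B=\{1,2\}$, and let $A$ consist of powers of $2$.

We do not claim that the exponent $1/2$ is optimal. The example $F=x+y$,
$A=B=\{1,\dots,m\}$ shows that no bound valid for all $F$ can exceed
$O(m/\log m)$.

\pph {\bf The method.}
Cauchy's formula
$$\det\Bigl(\frac1{b_j-x_i}\Bigr)_{i,j\le n}
=\pm\frac{\prod_{i<j}(x_i-x_j)\prod_{i<j}(b_i-b_j)}{\prod_{i,j}(b_j-x_i)}$$
has $n^2$ factors in the denominator, while each term in the expansion of the
determinant has only $n$. We take for the $x_i$ zeros or poles of the functions
$F(a,\cdot)$, and argue as follows:

\smallskip
1) pass to a number field, and choose a coordinate in which these points have
average height comparable to the average height $H$ of the cross-ratios of the
values of $F$;

2) use the rank $r$ to bound the heights of the Cauchy determinants;

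3) take a quotient of four determinants in which the Vandermonde factors cancel,
and deduce that signed products of the $m^2$ values of $F$ have small height;

4) prove, at each place separately, that some such signed product is large.

\smallskip
The rank is used once in 2) and once more in comparing 3) with 4), which
accounts for the square root. Two difficulties are absent when $F$ is linear.
The function may factor through a map of the $y$-line, and then no coordinate as
in 1) need exist. Also, the contributions of zeros and poles may cancel in 4).
We deal with the first by L\"uroth's theorem, and with the second by studying
the sign pattern of $\log|F|_v$. The second step costs the factor $\log m$.

Playing the product formula against the logarithmic energy of a large
configuration is an established technique; see \cite{HS99} and \cite{Bak06}.
I also recall that a square-root bound for the original one-set problem on
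$a+b$ (Problem 126 in \cite{Blo}) was announced in 2026, with a machine-found
proof based on the positivity of logarithmic kernels. Steps 2) and 3) belong to
that circle of ideas, although no result from it is used. Section \ref{local}
uses two standard devices of harmonic analysis, the Rademacher--Menshov
decomposition of an interval and randomly shifted dyadic grids.

\begin{center}
---
\end{center}

\pph {\bf Earlier bounds.}
For general $F$, the best previous bound known to me is
$\rk F(A,B)\gg_d\log m$. It follows from the uniform Mordell--Lang theorem for
tori \cite{Rem02}, \cite{AV09}, applied to a curve
$x\mapsto(F(x,b_1),\dots,F(x,b_k))$ with $k$ bounded. Bounds of this kind, which
are exponential in the rank, underlie the sum-product results of \cite{RZ15} and
\cite{HMS26}. An argument that looks at only boundedly many elements of $B$
cannot give a power of $m$: Erd\H{o}s, Stewart and Tijdeman \cite{EST88} found,
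for $|B|=2$, sets $A$ such that only $(\log|A|)^{O(1)}$ primes divide the sums
$a+b$.

A related question concerns iterated products. Balog, Roche-Newton and Zhelezov
\cite{BRZ17} conjectured that for real sets the $k$-fold product set of $A-A$
exceeds any given power of $|A|$ once $k$ is large. This was confirmed by the
method of higher convexity \cite{HRR22}. Corollary \ref{cor} gives such growth
for every non-split $F$ over $\C$, with an exponent linear in $k$.

\medskip
We write $h$ for the absolute logarithmic Weil height, with $h(\infty)=0$. The
one substantial result that we quote is the uniform Bogomolov theorem for
curves in a torus.

\pph \label{bog} {\bf Theorem of Bombieri--Zannier and Schmidt}
\cite{BZ95}, \cite{Sch96}; see also \cite[\S4.2]{BG06}.
For every $e$ there are $\delta>0$ and $N_0$ with the following property. An
irreducible curve of degree at most $e$ in $\Gm^2$ over $\Qb$ that is not a
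translate of a subtorus contains at most $N_0$ points $(z_1,z_2)$ with
$h(z_1)+h(z_2)\le\delta$. \qed

\section{Constructing separated families}

\pph \label{sepdef}
A \emph{separated family} of size $m$ and degree at most $D$ consists of
nonconstant functions $f_a\in\C(y)$ of degree at most $D$, indexed by a set $A$
with $m$ elements, together with a set $B\subset\PP^1(\C)$ of $m$ points. We
require that the supports of the divisors $Z_a=\dv f_a$ be disjoint from each
other and from $B$. The \emph{rank} of the family is the rank $r$ of the group
$\Gamma$ generated by the numbers $f_a(b)$, $a\in A$, $b\in B$.

\pph \label{constr}
Let $F$ be non-split of degree at most $d$, and let $A,B\subset\C$ have at least
$m$ elements each, with $m$ large in terms of $d$. We construct a separated
family of size $n=\lfloor m/20d^2\rfloor$, degree at most $2d$ and rank at most
$\rk F(A,B)$.

\medskip
{\bf Step 1.} Consider $\dv F$ on $\PP^1\times\PP^1$. Let $\mathcal C$ be the
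union of those of its components that are not fibres of either projection. If
$\mathcal C$ were empty, the horizontal and vertical parts of $\dv F$ would each
have degree zero, and $F$ would be split. Hence every set
$\mathcal C_a=\{y:(a,y)\in\mathcal C\}$ is nonempty. It has at most $2d$ points,
and every $y$ lies in $\mathcal C_a$ for at most $2d$ values of $a$.

\medskip
{\bf Step 2.} Discard those $a\in A$ for which the line $\{a\}\times\PP^1$ is a
component of $\dv F$ or contains a point common to two components. Their number
is bounded in terms of $d$. For every remaining $a$,
$$\dv F(a,\cdot)=W+W_a,\qquad \supp W_a=\mathcal C_a,$$
where $W$ comes from the horizontal components and does not depend on $a$.

\medskip
{\bf Step 3.} Each $\mathcal C_a$ meets at most $4d^2$ of the others. So we can
choose greedily $a_1,\dots,a_{2n}$ among the remaining elements with pairwise
disjoint sets $\mathcal C_{a_i}$. Put
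$$f_i=F(a_{2i-1},\cdot)/F(a_{2i},\cdot),\qquad 1\le i\le n.$$
These functions are nonconstant, have degree at most $2d$, and their divisors
have disjoint supports.

\medskip
{\bf Step 4.} Remove from $B$ the points of $\supp W$ and of the
$\mathcal C_{a_i}$. There are at most $2d+4dn$ of them, so we can keep $n$ of
the other points. For each such $b$, the number $f_i(b)$ is a quotient of two
elements of $F(A,B)$.

\pph \label{main} {\bf Theorem.}
For every $d$ there are $c_d>0$ and $m_d$ with the following property. Let
$F\in\C(x,y)$ be non-split of degree at most $d$, and let $A,B\subset\C$ be
finite sets with $|A|,|B|\ge m\ge m_d$. Then
$$\rk F(A,B)\ \ge\ c_d\,(m/\log m)^{1/2}.$$

\medskip
By \ref{constr}, this follows from the corresponding statement for separated
families, Theorem \ref{core} below.

\pph \label{cor} {\bf Corollary.}
Let $m$ be large in terms of $d$, let all the sets below be finite with at least
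$m$ elements, and put $\rho=c_d(m/\log m)^{1/2}$.
\begin{enumerate}[(i)]
\item If $F\in\Z[x,y]$ is non-split of degree at most $d$ and $A,B\subset\Z$,
then the product of the nonzero values $F(a,b)$ has at least $\rho$ distinct
prime factors.
\item If $F\in\C(x,y)$ is non-split of degree at most $d$, then for every
$k\ge1$ there are at least $\rho^k/k!$ distinct products of $k$ elements of
$F(A,B)$.
\item Let $F\in\C[x_1,\dots,x_n]$ have degree at most $d$ in each variable, and
suppose it is not a product of polynomials in one variable. Then its nonzero
values on $A_1\times\dots\times A_n$ generate a group of rank at least $\rho$.
\end{enumerate}

\medskip
{\bf Proof of the corollary.}
(i) The rank is at most the number of prime factors.

(ii) The set $F(A,B)$ contains $r\ge\rho$ multiplicatively independent elements.
They have $\binom{r+k-1}{k}\ge r^k/k!$ distinct products of length $k$.

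(iii) If $\partial_i\partial_j\log F=0$ for all $i\ne j$, then $F$ is a product
of polynomials in one variable. So, after renumbering, the polynomial
$R=F\,\partial_1\partial_2F-\partial_1F\,\partial_2F$ is nonzero. It has degree
at most $2d<m$ in each variable. Hence there are $a_i\in A_i$, $i\ge3$, with
$R(x,y,a_3,\dots,a_n)\ne0$. The polynomial $F(x,y,a_3,\dots,a_n)$ is then
non-split, and Theorem \ref{main} applies to it. \qed

\section{Heights: the global estimates}

From now on $C$ and $c$ denote positive constants that depend only on $D$ and
may change from line to line. We assume that $m$ is large in terms of $D$. The
symbol $\E$ denotes the average over independent uniformly distributed elements
of $A$ and $B$.

\pph \label{reduced} {\bf Reduced families.}
We call a separated family \emph{reduced} if $m$ is even and the following
conditions hold.
\begin{enumerate}[(a)]
\item The functions $f_a$, their zeros and poles, and the points of $B$ are
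defined over a number field $K$.
\item There are nonzero integers $n_1,\dots,n_s$, independent of $a$, such that
$Z_a=\sum_j n_j[x_j(a)]$ with distinct points $x_1(a),\dots,x_s(a)$. Note that
$s\ge2$, $\sum n_j=0$ and $\sum|n_j|\le2D$.
\item For every $a_0\in A$ and every field $L$ with
$\Qb\subset L\subsetneq\Qb(y)$, there are at most $m/2$ indices $a$ with
$f_a/f_{a_0}\in L$.
\end{enumerate}
Throughout this section the family is reduced.

For a place $v$ of $K$, let $|\cdot|_v$ extend the usual absolute value of
$\Q_v$, and put $w_v=[K_v:\Q_v]/[K:\Q]$. Put $\epsilon_v=1$ if $v$ is infinite
and $\epsilon_v=0$ otherwise. Then $\sum w_v\epsilon_v=1$, and for
$\gamma\in K^*$
$$h(\gamma)=\sum_v w_v\log^+|\gamma|_v
=\frac12\sum_v w_v\bigl|\log|\gamma|_v\bigr|.$$
Define the cross-ratios and their average height by
$$\chi(a,a';b,b')=\frac{f_a(b)\,f_{a'}(b')}{f_{a'}(b)\,f_a(b')},\qquad
H=\E\,h\bigl(\chi(a,a';b,b')\bigr).$$
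Call a function on $A$ or on $B$ \emph{balanced} if it takes the values $\pm1$
and has sum zero. Put
$$N_v=\max_{\phi,\psi\ \mathrm{balanced}}
\bigl|\E\,\phi(a)\psi(b)\log|f_a(b)|_v\bigr|.$$
The numbers $H$ and $N_v$ do not change if we change the coordinate $y$ or
multiply the $f_a$ by constants.

\pph \label{lower} {\bf Proposition.} $H\ge c$.

\pf Fix distinct $a,a_1,a_2\in A$ and a point $b'\in B$. Consider the map
$$b\longmapsto\bigl(\chi(a_1,a;b,b'),\ \chi(a_2,a;b,b')\bigr).$$
Its fibres have at most $2D$ points, and it parametrizes a curve of degree at
most $4D$. This curve is not a translate of a subtorus, because the divisors
$Z_{a_1}-Z_a$ and $Z_{a_2}-Z_a$ are linearly independent. By Theorem \ref{bog},
the heights of the two coordinates have sum greater than $\delta$ for all but
$2DN_0$ points $b\in B$. Averaging over $a,a_1,a_2,b,b'$ gives
$2H\ge\delta(1-3/m)(1-2DN_0/m)$. \qed

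\pph \label{rigid} {\bf Lemma.}
Given $D$ and $k$, there are $N\ge3$ and $C_1$ with the following property. Let
$g_1,\dots,g_k$ be nonzero functions of degree at most $2D$ that generate the
field $\Qb(y)$ over $\Qb$. Let $b_1,\dots,b_{N+1}\in\PP^1(\Qb)$ be points that
are not zeros or poles of the $g_i$. Suppose that $b_1,\dots,b_N$ are distinct
and $(b_1,b_2,b_3)=(\infty,0,1)$. Then every $b_j$, and every zero and pole of
every $g_i$, has height at most
$$C_1\Bigl(1+\sum_{i,j}h\bigl(g_i(b_j)/g_i(b_1)\bigr)\Bigr).$$

\pf We may assume that $b_{N+1}\ne\infty$, since otherwise we can replace it by
$b_2$. We may also assume that $g_i(\infty)=1$. Then $g_i=P_i/Q_i$ with coprime
monic polynomials of equal degree. There are finitely many choices for these
degrees; fix one.

The admissible tuples, made of the coefficients of the $P_i,Q_i$ and of
$b_4,\dots,b_{N+1}$, form a constructible subset $T$ of an affine space over
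$\Qb$. Indeed, the $g_i$ generate $\Qb(y)$ exactly when the polynomials
$P_i(y)Q_i(z)-P_i(z)Q_i(y)$ have greatest common divisor $y-z$, and this is a
constructible condition. Let $\Phi$ be the map on $T$ that records the values
$g_i(b_j)$.

Take $N>2D(2Dk)^2$. We claim that $\Phi$ has finite fibres. Suppose that $(g,b)$
and $(g',b')$ have the same image. The maps $g=(g_1,\dots,g_k)$ and $g'$
parametrize irreducible curves of degree at most $2Dk$. These curves have at
least $N/2D$ points in common, so they coincide by B\'ezout's theorem. Both maps
are birational, hence $g'=g\circ\sigma$ with $\sigma\in\mathrm{PGL}_2(\Qb)$. Now
$\sigma(b'_j)$ lies in the finite set $g^{-1}(g(b_j))$. The cases $j=1,2,3$
leave finitely many possibilities for $\sigma$, and then there are finitely many
for the $b'_j$. This proves the claim.

Partition $T$ into irreducible locally closed pieces. By the claim, on each
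piece every coordinate function is algebraic over the field generated by the
components of $\Phi$. So it satisfies an equation whose coefficients are
polynomials in $\Phi$, with a leading coefficient that does not vanish
identically on the piece. Where these leading coefficients are nonzero, the
usual bound for the height of a root gives $h(t)\ll1+h(\Phi(t))$. The rest of
the piece has smaller dimension, and we treat it by induction. Thus the bound
holds on all of $T$. Finally, the heights of the roots of $P_i$ and $Q_i$ are
bounded linearly in terms of the heights of their coefficients. \qed

\pph \label{coord} {\bf Proposition.}
There is a coordinate $y$ on $\PP^1$, defined over $K$, such that $\infty\in B$
and
$$U:=1+\E\,h(b)+\E\sum_j h(x_j(a))\ \le\ CH.$$

\pf Choose $a_0,a_1,\ldots\in A$ independently at random, and put
$g_i=f_{a_i}/f_{a_0}$ and $L_i=\Qb(g_1,\dots,g_i)$. As long as
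$L_{i-1}\ne\Qb(y)$, condition (c) shows that $L_i\ne L_{i-1}$ with conditional
probability at least $1/2$. After the first strict increase the field has index
at most $2D$ in $\Qb(y)$, and each further increase at least halves the index.
So there is $k=k(D)$ such that $L_k=\Qb(y)$ with probability at least $3/4$.

Let $N$ be given by Lemma \ref{rigid} for $k+1$ functions, and choose
$b_1,\dots,b_{N+1}\in B$ independently at random. Put
$$S=\sum_{i=1}^{k+1}\sum_{j=2}^{N+1}h\bigl(\chi(a_i,a_0;b_j,b_1)\bigr).$$
Its expectation is $(k+1)NH$. With probability at least $1/2$, we have
$L_k=\Qb(y)$ and the points $b_1,\dots,b_N$ are distinct. Hence we can fix
$a_0,\dots,a_k$ and $b_1,\dots,b_N$ with these two properties so that the
average of $S$ over $a_{k+1}$ and $b_{N+1}$ is at most $2(k+1)NH$.

Take the coordinate in which $(b_1,b_2,b_3)=(\infty,0,1)$, and apply Lemma
\ref{rigid} to $g_1,\dots,g_{k+1}$. Since the supports are disjoint, every zero
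or pole of $f_{a_{k+1}}$ is a zero or pole of one of these functions. (If
$a_{k+1}=a_0$, use any nonconstant $g_i$.) Therefore
$$h(b_{N+1})+\sum_jh(x_j(a_{k+1}))\le C(1+S).$$
Averaging gives $U\le C(1+H)$, and $1\le CH$ by Proposition \ref{lower}. \qed

\pph \label{auer} {\bf Lemma.}
There are numbers $\lambda_v\ge0$ with $\sum w_v\lambda_v\le2r$ such that
$$\bigl|\log|\gamma|_v\bigr|\le\lambda_v\,h(\gamma)
\qquad\text{for all $\gamma\in\Gamma$ and all $v$.}$$

\pf The vectors $(\log|\gamma|_v)_v$, $\gamma\in\Gamma$, span a real vector
space of dimension at most $r$. Give it the norm
$\|\xi\|=\frac12\sum w_v|\xi_v|$, so that the vector of $\gamma$ has norm
$h(\gamma)$. Choose a basis $e_i$ of unit vectors whose determinant has the
largest possible absolute value (an Auerbach basis). By Cramer's rule, the
coordinates of any $\xi$ in this basis are at most $\|\xi\|$ in absolute value.
So $\lambda_v=\sum_i|e_{i,v}|$ has the required properties. \qed

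\pph \label{cauchy} {\bf Proposition.}
$$\sum_v w_vN_v\ \le\ \frac{Cr}{m}\bigl((r+1)H+\log m\bigr).$$

\pf Use the coordinate of Proposition \ref{coord}. All the points $x_j(a)$ are
finite, because $\infty\in B$. Divide each $f_a$ by $f_a(\infty)$; its values on
$B$ stay in $\Gamma$. We agree that $b-x$ means $1$ when $b=\infty$. Then for
all $b\in B$
$$f_a(b)=\prod_j\bigl(b-x_j(a)\bigr)^{n_j}.$$
Put
$$u(a)=\sum_jh(x_j(a)),\qquad
e_v(a)=\epsilon_v+\sum_{i\ne j}\bigl|\log|x_i(a)-x_j(a)|_v\bigr|.$$
The elementary inequalities for heights give
\begin{equation}\label{elem}
h(f_a(b))\le C\bigl(1+u(a)+h(b)\bigr),\qquad
\sum_vw_ve_v(a)\le C\bigl(1+u(a)\bigr).
\end{equation}

\begin{enumerate}[(i)]
\item We claim that for all $a,b,j,v$
\begin{equation}\label{near}
-\log|b-x_j(a)|_v\ \le\ \bigl|\log|f_a(b)|_v\bigr|+C\,e_v(a).
\end{equation}
This is trivial for $b=\infty$. Otherwise write $x_i=x_i(a)$. If
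$$|b-x_j|_v\ge2^{-\epsilon_v}\min_{i\ne j}|x_i-x_j|_v,$$
then the left side of \eqref{near} is at most $e_v(a)$. If not, then for each
$i\ne j$ the numbers $\log|b-x_i|_v$ and $\log|x_j-x_i|_v$ differ by at most
$\epsilon_v\log2$. Hence $n_j\log|b-x_j|_v$ differs from $\log|f_a(b)|_v$ by at
most $Ce_v(a)$. Since $|n_j|\ge1$, the claim follows.

\item For subsets $A'\subset A$ and $B'\subset B$ with $m/2$ elements each, put
$$\Delta_j(A',B')=\det\Bigl(\frac1{b-x_j(a)}\Bigr)_{a\in A',\,b\in B'}.$$
In a term of the expansion, each $a$ and each $b$ occurs at most once. By
\eqref{near}, Lemma \ref{auer} and \eqref{elem}, the logarithm of the $v$-adic
absolute value of every term is therefore at most
$C\lambda_vmU+C\sum_{a\in A}e_v(a)$. It follows that
$$\log^+|\Delta_j(A',B')|_v\le C\lambda_vmU+C\sum_{a\in A}e_v(a)
+\epsilon_v\,m\log m.$$
Sum over $v$ with the weights $w_v$, and use $U\le CH$. This gives
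\begin{equation}\label{detheight}
h\bigl(\Delta_j(A',B')\bigr)\le Cm\bigl((r+1)H+\log m\bigr).
\end{equation}

\item Cauchy's formula says that
$$\Delta_j(A',B')=\pm\,V_j(A')\,V(B')\prod_{a\in A',\,b\in B'}
\bigl(b-x_j(a)\bigr)^{-1}.$$
Here $V_j(A')$ and $V(B')$ are the Vandermonde determinants of the points
$x_j(a)$, $a\in A'$, and of the finite points of $B'$. (If $\infty\in B'$, the
formula follows by passing to the limit.) Both are nonzero.

Let $\phi$ and $\psi$ be balanced, with level sets $A_\pm$ and $B_\pm$. The
Vandermonde determinants cancel in the quotient
$$\frac{\Delta_j(A_+,B_-)\,\Delta_j(A_-,B_+)}
{\Delta_j(A_+,B_+)\,\Delta_j(A_-,B_-)}
=\pm\prod_{a,b}\bigl(b-x_j(a)\bigr)^{\phi(a)\psi(b)}.$$
Raise this to the power $n_j$ and multiply over $j$. By \eqref{detheight}, the
element
$$\gamma_{\phi,\psi}=\prod_{a,b}f_a(b)^{\phi(a)\psi(b)}\in\Gamma$$
has height at most $Cm((r+1)H+\log m)$.

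\item By definition, $N_v$ is the maximum of
$m^{-2}\bigl|\log|\gamma_{\phi,\psi}|_v\bigr|$ over $\phi$ and $\psi$. So Lemma
\ref{auer} gives $N_v\le C\lambda_v((r+1)H+\log m)/m$. It remains to sum over
$v$. \qed
\end{enumerate}

\section{Finite and infinite places: the local estimate}
\label{local}

\pph \label{core} {\bf Theorem.}
For every $D$ there is $c>0$ such that the rank $r$ of any separated family of
size $m\ge2$ and degree at most $D$ satisfies
$$r+1\ \ge\ c\,(m/\log m)^{1/2}.$$

\pph {\bf Proof of Theorem \ref{core}.}
We use induction on $D$. We may assume that $m$ is large, and we may replace $m$
by a positive proportion of it that depends only on $D$.

\begin{enumerate}[(i)]
\item Choose a coordinate in which all the zeros and poles and all the points of
$B$ are finite. Let $R\subset\C$ be the $\Q$-algebra generated by these points,
the inverses of their nonzero differences, and the leading coefficients of the
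$f_a$ together with their inverses. By the Nullstellensatz there is a
homomorphism $R\to\Qb$. It keeps the points distinct, so it carries our family
to a separated family of the same size and degree. The new group of values is a
homomorphic image of $\Gamma$, so the rank does not increase. Thus we may assume
\ref{reduced}(a).

There are boundedly many possible lists of multiplicities. After passing to a
subfamily and a subset of $B$, we may also assume that \ref{reduced}(b) holds
and that $m$ is even.

\item Suppose that \ref{reduced}(c) fails. Then there is a set $A_1\subset A$
with $|A_1|>m/2$ such that all the quotients $f_a/f_{a'}$, $a,a'\in A_1$, lie in
a proper subfield $L$. These quotients are nonconstant for $a\ne a'$. So
$L=\Qb(g)$ with $\deg g\ge2$, by L\"uroth's theorem.

Take distinct $a,a',a''\in A_1$. The divisors $Z_a-Z_{a'}$ and $Z_a-Z_{a''}$ are
pullbacks under $g$, so their supports are unions of fibres of $g$. The
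intersection of these supports is $\supp Z_a$, which is therefore a union of
fibres too. Hence $Z_a$, being the part of $Z_a-Z_{a'}$ carried by these fibres,
is the pullback of a divisor, necessarily of degree zero. Thus
$f_a=f'_a\circ g$ for some $f'_a$.

The functions $f'_a$, $a\in A_1$, have degree at most $D/2$, and their divisors
have disjoint supports. These supports avoid $g(B)$, which has at least $m/D$
points, and $f'_a(g(b))=f_a(b)$. The theorem now follows from the induction
hypothesis. (For $D=1$ this case cannot occur.)

\item We may therefore assume that the family is reduced. In \ref{proofloc} we
prove the following \emph{local inequality}. For every $\eta>0$ there is a
constant $C_\eta$, depending only on $D$ and $\eta$, such that for all $v$
\begin{equation}\label{loc}
\E\,\bigl|\log|\chi(a,a';b,b')|_v\bigr|\ \le\
C_\eta\,N_v\log m+\eta\,\epsilon_v.
\end{equation}
Summing with the weights $w_v$ gives
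$$2H\le C_\eta\log m\sum_vw_vN_v+\eta.$$

\item Take for $\eta$ the constant of Proposition \ref{lower}, so that
$\eta\le H$. Proposition \ref{cauchy} then gives
$$H\ \le\ \frac{Cr\log m}{m}\bigl((r+1)H+\log m\bigr).$$
Divide by $H\ge c$. We obtain
$$m\le C\bigl((r+1)^2\log m+r\log^2m\bigr),$$
and the theorem follows.
\end{enumerate}

\pph \label{proofloc} {\bf Proof of the local inequality.}
Fix $v$ and write $|\cdot|$ for $|\cdot|_v$. Choose a coordinate over $K$ in
which all the zeros and poles and all the points of $B$ are finite. For a pair
$p=(a,a')$, let $u_p(b)$ be $\log|f_a(b)/f_{a'}(b)|$ minus its mean over $B$.
The left side of \eqref{loc} equals $\E|u_p(b)-u_p(b')|$, so it is at most
$2\,\E|u_p(b)|$. If $a=a'$, then $u_p=0$. Otherwise
\begin{equation}\label{up}
u_p(b)=c_p+\sum_{i=1}^t\nu_i\log|b-x_i|.
\end{equation}
Here $x_1,\dots,x_t$ are the zeros and poles of $f_a/f_{a'}$, and the $\nu_i$
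are integers with $\sum|\nu_i|\le4D$. These data depend on $p$.

Call a family of sets \emph{laminar} if any two of its members are nested or
disjoint. We first show that functions built from a laminar family correlate
with $u_p$ only weakly. We then show that the sign of $u_p$, or of a close
approximation to it, is such a function.

\begin{enumerate}[(i)]
\item \emph{Test functions.}
Let $\mathcal L$ be a laminar family of subsets of $B$. Suppose that for each
$p$ we are given a function $\sigma_p:B\to\{-1,0,1\}$ whose value at $b$ is
determined by the membership of $b$ in at most $q$ sets of $\mathcal L$. These
sets may depend on $p$. We claim that
\begin{equation}\label{test}
\E\,u_p(b)\sigma_p(b)\ \le\ 8(2q+1)(1+\log_2m)\,N_v.
\end{equation}

Number the points of $B$ so that every member of $\mathcal L$ is an interval.
This is possible for a laminar family, by induction on its maximal proper
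members. Then $B$ is divided into at most $2q+1$ intervals on which $\sigma_p$
is constant. Every interval is a disjoint union of dyadic intervals, with at
most two of each length $2^l\le m$. Hence
$$\sigma_p=\sum_l\sum_{|I|=2^l}\kappa_I(p)\,1_I,\qquad
\sum_{|I|=2^l}|\kappa_I(p)|\le2(2q+1),$$
where $I$ runs over the dyadic intervals contained in $B$.

Fix $l$, and let $s_I$ be independent random signs, one for each $I$ of length
$2^l$. The $l$-th inner sum at $b$ is the expectation of $\phi(p)\psi(b)$, where
$$\phi(p)=\sum_Is_I\kappa_I(p),\qquad\psi=\sum_Is_I1_I.$$
For any choice of the signs, put
$$\phi^*(a)=\E_{a'}\bigl(\phi(a,a')-\phi(a',a)\bigr),\qquad
\psi^*=\psi-\E\psi.$$
Then
$$\E\,u_p(b)\phi(p)\psi(b)=\E\,\phi^*(a)\psi^*(b)\log|f_a(b)|.$$
Both $\phi^*$ and $\psi^*$ have mean zero, and $|\phi^*|\le4(2q+1)$,
$|\psi^*|\le2$. Since $m$ is even, the balanced functions are the extreme points
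of the convex set of functions that have mean zero and are bounded by $1$. So
the last average is at most $8(2q+1)N_v$. Summing over $l$ proves \eqref{test}.

\item \emph{Finite places.}
The open and closed discs of $K$ cut out a laminar family on $B$. Take
$\sigma_p=\sgn u_p$. Divide $B$ into parts according to which $x_i$ is nearest
to $b$, breaking ties by the smallest index. We have $|b-x_i|<|b-x_l|$ exactly
when $|b-x_i|<|x_i-x_l|$. So the part containing $b$ is determined by at most
$t^2$ discs.

On the $i$-th part, $|b-x_l|=\max(|b-x_i|,|x_i-x_l|)$ for every $l$. By
\eqref{up}, $u_p(b)$ is there a piecewise linear function of $\log|b-x_i|$ with
at most $t$ pieces. The real line splits into at most $3t$ intervals, some
possibly single points, on which this function has constant sign. Hence
$\sigma_p$ is determined by boundedly many discs. Now \eqref{test} gives
\eqref{loc}.

\item \emph{Infinite places: an approximation.}
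We regard the points as lying in $\C$. Let $\mathcal G_k$, $k\in\Z$, be random
nested partitions of $\C$ into half-open squares of side $2^{-k}$, each a
uniformly distributed translate of the standard grid. To construct them,
translate the unit grid at random and bisect repeatedly for $k>0$. For $k<0$,
choose successively and independently one of the four ways of grouping the
squares.

For $x\ne y$, let $k(x,y)$ be the largest $k$ such that $x$ and $y$ lie in the
same square of $\mathcal G_k$. The probability that $\mathcal G_k$ separates $x$
from $y$ is at most $\sqrt2\cdot2^k|x-y|$. So $k(x,y)$ is almost surely finite,
and the ratio $\theta=2^{-k(x,y)}/|x-y|$ satisfies
$$\operatorname{Prob}(\theta\ge z)\le3/z\qquad(z>0).$$
Let $z_k(x)$ be the centre of the square of $\mathcal G_k$ that contains $x$.
Fix an integer $L\ge4$ and put
$$G(x,y)=\log|z_{k+L}(x)-z_{k+L}(y)|,\qquad k=k(x,y).$$
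The two centres are distinct and lie in one square of $\mathcal G_k$. Hence
\begin{equation}\label{range}
-(k+L)\log2\ \le\ G(x,y)\ \le\ -(k-\tfrac12)\log2.
\end{equation}
The distance between the centres differs from $|x-y|$ by at most
$\sqrt2\cdot2^{-L}\theta|x-y|$. So if $\theta\le2^{L/2}$, then
$\bigl|G(x,y)-\log|x-y|\bigr|\le3\cdot2^{-L/2}$. If $\theta>2^{L/2}$, then by
\eqref{range} this error is at most $L+\log\theta$. By the tail bound for
$\theta$, the expected error is $O(L2^{-L/2})$, uniformly in $x$ and $y$.

Put $\tilde u_p(b)=c_p+\sum_i\nu_iG(x_i,b)$, with $\tilde u_p=0$ if $a=a'$.
Choose $L$ large in terms of $D$ and $\eta$. Then there is a choice of the
partitions for which $k(x,y)$ is finite for all pairs of our points and
$$\E\,|u_p(b)-\tilde u_p(b)|\le\eta/4.$$
Fix this choice and put $\sigma_p=\sgn\tilde u_p$. Then
\begin{equation}\label{approx}
\E\,|u_p(b)|\ \le\ \E\,u_p(b)\sigma_p(b)+\eta/2.
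\end{equation}

\item \emph{Infinite places: the sign pattern.}
The squares of all the $\mathcal G_k$ form a laminar family. We show that
$\sigma_p$ is determined by a number of squares bounded in terms of $D$ and $L$.

Divide $B$ into parts according to which $i$ maximizes $k(x_i,b)$, breaking ties
by the smallest index. We have $k(x_i,b)>k(x_l,b)$ exactly when $b$ lies in the
square of $\mathcal G_{k(x_i,x_l)+1}$ that contains $x_i$. So the part
containing $b$ is determined by at most $t^2$ squares.

Let $b$ lie in the $i$-th part. Put $k=k(x_i,b)$, $k_l=k(x_i,x_l)$ for $l\ne i$,
and $k_i=+\infty$. Then $k(x_l,b)=\min(k,k_l)$ for every $l$. We make two
observations.

First, whether $k$ lies in a given interval of integers is determined by at most
two squares containing $x_i$.

Second, for a given value of $k$, the point $b$ lies in the square of
$\mathcal G_k$ containing $x_i$. The number $\tilde u_p(b)$ then depends only on
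which of its $4^L$ subsquares in $\mathcal G_{k+L}$ contains $b$.

It is therefore enough to show that, apart from boundedly many exceptional
values of $k$, the integers split into boundedly many intervals on each of which
$\sigma_p$ is constant.

Declare $k$ exceptional if $|k-k_l|\le L$ for some $l\ne i$. The other integers
form at most $t$ intervals. Let $k$ vary in one of them. If $k_l<k-L$, then
$z_{k_l+L}(b)=z_{k_l+L}(x_i)$, so $G(x_l,b)=G(x_l,x_i)$ does not depend on $b$.
If $k_l>k+L$, then $z_{k+L}(x_l)=z_{k+L}(x_i)$, so $G(x_l,b)=G(x_i,b)$. On this
interval, therefore,
$$\tilde u_p(b)=c'+\nu'\,G(x_i,b)$$
with constants $c'$ and $\nu'$.

If $\nu'=0$, the sign is constant. Otherwise $-c'/\nu'$ lies in the range
\eqref{range} for at most $L+1$ consecutive values of $k$. Declare these
exceptional as well. The sign is constant for the smaller values of $k$ in the
interval, and constant for the larger ones.

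Thus \eqref{test} applies with $q$ bounded in terms of $D$ and $L$. Together
with \eqref{approx}, it gives \eqref{loc}. This completes the proof of the local
inequality, and hence of Theorems \ref{core} and \ref{main}. \qed
\end{enumerate}

\bigskip

\end{document}
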